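# Exponential mixing and counting with power savings for relatively Anosov groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bowen–Margulis–Sullivan measure of a relatively Anosov group is exponentially mixing, for every linear form with finite critical exponent. We also obtain power-saving error terms in orbit counting and, for torsion-free groups, in the prime orbit theorem. For Zariski dense groups we continue the multivariable Poincaré series to a tube of uniform width, and prove local mixing with a complete asymptotic expansion. The mixing and orbit counting theorems extend to strongly positively recurrent transverse groups.

## 1. Introduction

### Setting

Let $G$ be the identity component of a semisimple real algebraic group without compact factors, and let $\theta$ be a nonempty symmetric set of simple roots. We use the notation of Canary–Zhang–Zimmer [CZZ], but drop the subscript $\theta$. Thus $\mathcal F$ is the flag manifold, $\mathfrak a$ the partial Cartan subspace, $\kappa:G\to\mathfrak a$ the partial Cartan projection, $B$ the partial Iwasawa cocycle, and $\iota$ the opposition involution.

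Let $\Gamma<G$ be a non-elementary $P_\theta$-transverse group with limit set $\Lambda$. Let $\phi\in\mathfrak a^*$ have finite critical exponent, rescaled so that $\delta^\phi(\Gamma)=1$. Put
$$|\gamma|=\phi\kappa(\gamma),\qquad \sigma=\phi B,\qquad \ell(\gamma)=\lim_n |\gamma^n|/n .$$
Let $\mu,\bar\mu$ be the Patterson–Sullivan measures of dimension 1 for $\phi$ and $\bar\phi=\phi\iota$ given by Patterson's construction.

The group acts properly on $\tilde\Omega=\Lambda^{(2)}\times\mathbb R$ by $\gamma(x,y,s)=(\gamma x,\gamma y,s+\sigma(\gamma,y))$. This action commutes with the translation flow $a_T$ and preserves
$$d\tilde m=e^{-\phi\mathcal G(x,y)}\,d\bar\mu(x)\,d\mu(y)\,ds,$$
where $\mathcal G$ is the Gromov product defined in §2. For compactly supported $f$ put $f^\Gamma=\sum_\gamma f\circ\gamma$. The Bowen–Margulis–Sullivan measure $m$ on $\Omega=\Gamma\backslash\tilde\Omega$ is defined by $m(f^\Gamma)=\tilde m(f)$. For functions, $\|f\|$ means $\|f\|_\infty+\operatorname{Lip}f$.

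We assume one of the following throughout.

**(RA)** $\Gamma$ is relatively $P_\theta$-Anosov. This includes Anosov groups.

**(SPR)** $\phi$ is positive on the nonzero vectors of the limit cone, and every compact subset of $\tilde\Omega$ lies in a compact $K$ such that $\sum_{\gamma\in\Gamma_K}e^{-s|\gamma|}<\infty$ for some $s<1$. Here $\gamma\in\Gamma_K$ if some forward flow segment from $K$ to $\gamma K$ meets $\Gamma K$ only in $K\cup\gamma K$. This is strong positive recurrence; compare [ST, We].

### Results

**Theorem A.** The total mass $\|m\|$ is finite, and there is $\eta>0$ such that, for all Lipschitz $f_1,f_2$ supported in a compact $K\subset\tilde\Omega$ and all $T\ge0$,
$$\int f_1^\Gamma\cdot(f_2^\Gamma\circ a_T)\,dm=\frac{m(f_1^\Gamma)\,m(f_2^\Gamma)}{\|m\|}+O_K\big(\|f_1\|\|f_2\|e^{-\eta T}\big).$$

**Theorem B.** For some $\eta>0$,
$$\#\{\gamma\in\Gamma:|\gamma|\le T\}=\frac{e^T}{\|m\|}+O(e^{(1-\eta)T}).$$
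If $\Gamma$ is relatively Anosov and torsion-free, the number of primitive loxodromic conjugacy classes with $\ell(\gamma)\le T$ is $\operatorname{Li}(e^T)+O(e^{(1-\eta)T})$.

Replacing $\mathbb R$ by $\mathfrak a$ and $\sigma$ by $B$ gives a measure $m_{\mathfrak a}$ on $\Gamma\backslash(\Lambda^{(2)}\times\mathfrak a)$, with translations $a_Y$ for $Y\in\mathfrak a$. Let $r=\dim\mathfrak a$, and let $\mathcal F^{(2)}$ be the set of transverse pairs.

**Theorem C.** Suppose also that $\Gamma$ is Zariski dense.

1. The series $\sum_\gamma e^{-z\kappa(\gamma)}$, $z\in\mathfrak a^*_{\mathbb C}$, continues meromorphically to a tube $\|\operatorname{Re}z-\phi\|<\eta$. Its poles lie on one smooth hypersurface near $\phi$. It grows at most polynomially as $\operatorname{Im}z\to\infty$.

2. There are $\mathsf v\in\mathfrak a$ with $\phi(\mathsf v)=1$, $c>0$, and a positive definite form $q^*$ on $\ker\phi$ with the following property. For $f_1,f_2\in C_c^\infty(\mathcal F^{(2)}\times\mathfrak a)$ put $\operatorname{Cor}(Y)=\int f_1^\Gamma\cdot(f_2^\Gamma\circ a_Y)\,dm_{\mathfrak a}$. Then, uniformly in $w\in\ker\phi$,
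$$T^{\frac{r-1}2}\operatorname{Cor}(T\mathsf v+\sqrt T\,w)=c\,e^{-q^*(w)}m_{\mathfrak a}(f_1^\Gamma)\,m_{\mathfrak a}(f_2^\Gamma)+O(T^{-1/2}).$$
Moreover $T^{(r-1)/2}\operatorname{Cor}(T\mathsf v)$ has a complete asymptotic expansion in powers of $1/T$.

**Corollary D.** Let $\Gamma$ be relatively Anosov.

1. The hypersurface $\{\psi\in\mathfrak a^*:\delta^\psi(\Gamma)=1\}$ is real analytic.
2. If $\Gamma$ is Zariski dense, then $\#\{\gamma:\|\kappa(\gamma)\|_2<T\}\sim ce^{\delta T}$ for some $c,\delta>0$, where $\|\cdot\|_2$ is the Killing norm. When $\theta$ contains all simple roots, this counts orbit points in Riemannian balls.

### Previous results

The paper [CZZ] proves divergence of the Poincaré series and an entropy gap for peripheral subgroups. Finiteness and mixing of $m$ under (RA) are due to Blayac–Canary–Zhu–Zimmer [BCZZ] and Kim–Oh [KO]. The leading terms in Theorem B are in [CZZZ] and [BCZZ]. Wen [We] proved finiteness of $m$ for strongly positively recurrent groups.

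Exponential mixing was known in two cases.

- For geometrically finite groups in rank one, it is due to Li–Pan [LP] and Khalil [Kh].
- For Anosov groups, which have no cusps, Delarue–Monclair–Sanders [DMS] treat the irreducible projective case. Chow–Sarkar [CS] treat Zariski dense groups, for directions outside an exceptional cone.

Kim–Oh–Pan [KOP] proved local mixing with a complete expansion for Zariski dense, relatively Borel Anosov representations of *Fuchsian* groups satisfying a peripheral root-balance condition. They state exponential mixing of the flow on $\Omega$ as an expectation. For Anosov groups, a complete expansion was obtained in [GLW] under a Diophantine hypothesis. Edwards–Lee–Oh [ELO] deduce ball counting from local mixing, taken as a hypothesis, and we use their theorem for Corollary D(2). The hypersurface in Corollary D(1) was known to be $C^1$ [KOZ].

Theorem A confirms the expectation of [KOP] for all relatively Anosov groups, with no Zariski density assumption and no exceptional forms. Theorem C needs no Fuchsian, root-balance or Diophantine hypothesis. To my knowledge, even its leading term is new in this generality.

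### Method

We replace Markov codings by a Lipschitz partition of unity on $\Gamma\sqcup\Lambda$ (§3). We then show that $\mu$ is locally an exactly self-similar measure with an exponential moment (§4). This is related to the stationarity results of Connell–Muchnik [CM] and J. Li [LNP, Appendix].

The main step is a bilinear estimate for $e^{it\mathcal G(x,y)}$ (§5). Its proof adapts the form of Dolgopyat's argument [Do] due to Dyatlov–Jin [DJ]. The new point is to measure the size of a *pair* of cylinders by the mixed derivative of the phase on their product. Different contraction rates then never have to be compared. The use of such estimates to obtain spectral gaps follows Dyatlov–Zahl [DZ] and Li [Li].

Below, $\eta>0$ may decrease and $C,A$ may increase from line to line.

## 2. Geometry of the compactified group

### 2.1 Contraction estimates

We use the standard representations $V_\alpha$, $\alpha\in\theta$, with their adapted Euclidean norms [BQ]. Their highest weights $\varpi_\alpha$ are positive multiples of the fundamental weights and form a basis of $\mathfrak a^*$.

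A flag $y$ determines lines in $V_\alpha$ and $V_\alpha^*$, spanned by unit vectors $\hat y_\alpha$ and $\check y_\alpha$. The first lines embed $\mathcal F$ in $\prod\mathbb P(V_\alpha)$. Flags $x,y$ are transverse exactly when all $\langle\check x_\alpha,\hat y_\alpha\rangle$ are nonzero. We have
$$\varpi_\alpha\kappa(g)=\log\|g\|_{V_\alpha},\qquad \varpi_\alpha B(g,y)=\log\|g\hat y_\alpha\|,\qquad \varpi_\alpha\iota B(g,x)=\log\|g\check x_\alpha\|.$$
Define $\mathcal G$ by $\varpi_\alpha\mathcal G(x,y)=\log|\langle\check x_\alpha,\hat y_\alpha\rangle|$. Then
$$\mathcal G(gx,gy)=\mathcal G(x,y)-\iota B(g,x)-B(g,y).\tag{2.1}$$

Let $\varrho(g)$ be the maximum over $\alpha$ of the ratio of the second to the first singular value on $V_\alpha$. Then $\varrho(g^{-1})=\varrho(g)$, and $\varrho(\gamma)\to0$ as $\gamma\to\infty$ in $\Gamma$. With $U=U_\theta$ the Cartan flag, on each $V_\alpha$ we have
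$$g/\|g\|=\pm\hat y_\alpha\otimes\check x_\alpha+O(\varrho(g)),\qquad y=U(g),\quad x=U(g^{-1}).\tag{2.2}$$

Use the norm $\|Y\|=\max_\alpha|\varpi_\alpha Y|$ on $\mathfrak a$, and its dual on $\mathfrak a^*$. Then $\|\kappa(\cdot)\|$ is subadditive. The Lipschitz constants of $g^{\pm1}$ and $B(g,\cdot)$ on $\mathcal F$, and also $1/\varrho(g)$, are $\ll e^{C\|\kappa(g)\|}$.

Let $X=\Gamma\sqcup\Lambda$. For $x\in\Lambda$ put $U(x)=x$ and $\varrho(x)=0$. The formula
$$d(p,q)=d_{\mathcal F}(Up,Uq)+\varrho(p)+\varrho(q)\qquad(p\ne q)$$
metrizes the compactification of [CZZ, Lemma 4.1]. Extend the cocycle to $\Gamma\times X$ by $B(\gamma,\beta)=\kappa(\gamma\beta)-\kappa(\beta)$.

Call $(\gamma,p)$ **$\varepsilon$-aligned** if $d(\gamma^{-1},p)\ge\varepsilon$. For $\beta\in\Gamma$, the pair $(\gamma,\beta)$ is $\varepsilon$-aligned exactly when $(\beta^{-1},\gamma^{-1})$ is.

**Lemma 2.1.** Suppose $(\gamma,p)$ and $(\gamma,q)$ are $\varepsilon$-aligned. With constants depending on $\varepsilon$:

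- (a) $\|B(\gamma,p)-\kappa(\gamma)\|\ll1$.
- (b) $\varrho(\gamma p)\ll\varrho(\gamma)\varrho(p)$ and $d(\gamma p,\gamma)\ll\varrho(\gamma)$.
- (c) $d(\gamma p,\gamma q)\ll\varrho(\gamma)d(p,q)$ and $\|B(\gamma,p)-B(\gamma,q)\|\ll d(p,q)$.
- (d) If $x,p\in\Lambda$ and $d(x,p)\ge\varepsilon$, then $B(\gamma,p)=\kappa(\gamma)+\mathcal G(x,p)+O(d(\gamma^{-1},x))$.

If $p\in\Lambda$, then (a) and (c) also hold on a ball about $p$ in $\mathcal F$ whose radius depends only on $\varepsilon$.

*Proof.* If (a) failed along a sequence, then $\varrho(\gamma_n)$ and $\varrho(p_n)$ would tend to 0. Along a subsequence, $\gamma_n^{-1}\to x$ and $p_n\to y$ with $x\ne y$ in $\Lambda$. By (2.2), $B(\gamma_n,p_n)-\kappa(\gamma_n)\to\mathcal G(x,y)$, which is finite by transversality. This proves (a), and (d) follows from (a) and (2.2).

The first part of (b) follows from (a) and submultiplicativity on $\wedge^2V_\alpha$. By (2.2), if $\|gv\|\gg\|g\|\|v\|$, then $gv$ makes an angle $O(\varrho(g))$ with the line of $U(g)$. Together with (a), this gives the second part.

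If $\varrho(p)$ or $\varrho(q)$ is bounded below, (c) follows from (a) and (b). Otherwise (2.2) and the angle estimate give
$$B(\gamma,p)=B(\gamma,Up)+O(\varrho(p)),\qquad d_{\mathcal F}(U(\gamma p),\gamma Up)\ll\varrho(\gamma p),$$
and likewise for $q$. This reduces (c) to flags $y$ with $\|\gamma\hat y_\alpha\|\gg\|\gamma\|$ for all $\alpha$. On these, $\log\|\gamma\hat y_\alpha\|$ is uniformly Lipschitz, and contraction follows from $\|\gamma v\wedge\gamma v'\|\le\varrho(\gamma)\|\gamma\|^2\|v\wedge v'\|$. The same lower bound persists on a small ball, which gives the last assertion. ∎

In particular each $\gamma$ acts on $X$ as a Lipschitz map. Let $\xi_p\in\Lambda$ be a point nearest to $p\in X$. By (b), $d(p,\xi_p)\ll\varrho(p)$, so $p\mapsto\xi_p$ is Lipschitz.

**Lemma 2.2.** For each $\varepsilon>0$ there is $a(\varepsilon)\in(0,1/4]$ with the following property. Suppose $\varrho(\gamma_i)\le a(\varepsilon)$ and $(\gamma_i,\gamma_{i+1}\cdots\gamma_np)$ is $\varepsilon$-aligned for $1\le i\le n$. Then, for $\gamma=\gamma_1\cdots\gamma_n$, the pair $(\gamma,p)$ is $\varepsilon/2$-aligned and $\varrho(\gamma)\le4^{1-n}\varrho(\gamma_n)$.

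*Proof.* We show by induction that also $d(\gamma^{-1},\gamma_n^{-1})\le\varepsilon/4$. Put $\gamma'=\gamma_1\cdots\gamma_{n-1}$. The induction hypothesis and $d(\gamma_np,\gamma_n)\le\varepsilon/4$ show that $(\gamma',\gamma_n)$ is $\varepsilon/2$-aligned. Now apply Lemma 2.1(b) to $(\gamma_n^{-1},\gamma'^{-1})$. ∎

### 2.2 The gap at infinity

Under either hypothesis,
$$|\gamma|\ge c\|\kappa(\gamma)\|-C.\tag{2.3}$$
Under (RA) this is [CZZ, Theorem 10.1].

**Lemma 2.3.** Let $x,y\in\Lambda$ and $g\in\Gamma$. Suppose $d(x,y)\ge\varepsilon$, $d(g^{-1}x,g^{-1}y)\ge\varepsilon$ and $\tau:=\sigma(g,g^{-1}y)\ge-1/\varepsilon$. Then
$$d(g,y)+d(g^{-1},g^{-1}x)\ll_\varepsilon\varrho(g),\qquad \tau=|g|+O_\varepsilon(1).$$

*Proof.* We may discard finitely many $g$. If $d(g,y)\ge\varepsilon/2$, then $-\tau=\sigma(g^{-1},y)=|g^{-1}|+O(1)$, which is impossible. So $d(g,x)\ge\varepsilon/2$, and hence $d(g^{-1}x,g^{-1})\ll\varrho(g)$. Thus $(g,g^{-1}y)$ is $\varepsilon/2$-aligned, and Lemma 2.1 gives the rest. ∎

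For finite $F\subset\Gamma$, let $\operatorname{Irr}(F)$ be the set of elements having no factorization $\gamma_1\gamma_2$ with $\gamma_1,\gamma_2\notin F$ and $(\gamma_1,\gamma_2)$ $4\varepsilon_0$-aligned.

**Lemma 2.4.** If $\varepsilon_0$ is small enough, then for every finite $F$ there is $s<1$ with $\sum_{\operatorname{Irr}(F)}e^{-s|\gamma|}<\infty$.

*Proof.* Assume (RA). Suppose $\gamma_1$ lies on a geodesic from $\mathrm{id}$ to $\gamma_1\gamma_2$ in a Groves–Manning cusp space. Then $\mathrm{id}$ lies on a geodesic from $\gamma_1^{-1}$ to $\gamma_2$, so these two elements cannot converge to the same boundary point. By [CZZ, Proposition 4.3], $(\gamma_1,\gamma_2)$ is $4\varepsilon_0$-aligned unless one factor lies in a fixed finite set.

For $\gamma\in\operatorname{Irr}(F)$, a geodesic from $\mathrm{id}$ to $\gamma$ therefore meets $\Gamma$ only near its endpoints. Its middle part lies in one horoball. So, up to a finite set, $\operatorname{Irr}(F)$ lies in finitely many sets $fPf'$ with $P$ peripheral. These have exponent less than 1 by [CZZ, Corollary 7.2].

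Assume (SPR). Given $\gamma$, choose $x,y'\in\Lambda$ at distance at least $\operatorname{diam}\Lambda/3$ from $\gamma,\gamma^{-1}$ respectively. For a large $K$ as in (SPR) and all but finitely many $\gamma$, the segment $\{(x,\gamma y')\}\times[0,\sigma(\gamma,y')]$ runs from $K$ to $\gamma K$.

Suppose it meets $\gamma_1K$, and put $\gamma_2=\gamma_1^{-1}\gamma$. By Lemma 2.3, $\gamma_1^{-1}$ is $O(\varrho(\gamma_1))$-close to $\gamma_1^{-1}x$, and $\gamma_2$ is $O(\varrho(\gamma_2))$-close to $\gamma_1^{-1}\gamma y'$. So again $(\gamma_1,\gamma_2)$ is $4\varepsilon_0$-aligned, with $\varepsilon_0$ depending only on $K$, unless one factor lies in a fixed finite set.

For $\gamma\in\operatorname{Irr}(F)$ the segment thus meets $\Gamma K$ only in $F'K\cup\gamma F'K$, with $F'$ finite. Cut it at its last visit to $F'K$ and its first visit to $\gamma F'K$. This shows that, up to a finite set, $\operatorname{Irr}(F)\subset F'\Gamma_KF'^{-1}$. ∎

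Fix such an $\varepsilon_0<\min(1,\operatorname{diam}\Lambda)/10$. Both (2.3) and Lemma 2.4 pass to $\bar\phi$ by inversion. Sections 3–6 use the hypotheses only through these two facts.

### 2.3 Shadows

**Lemma 2.5.** There is $\varepsilon_1>0$ with the following property. Suppose $(\gamma,p)$ and $(\gamma',p')$ are $\varepsilon_0$-aligned, $\gamma p=\gamma'p'$, $|\gamma'|\le|\gamma|$ and $\gamma\neq\mathrm{id}$. Then $(\gamma',\gamma'^{-1}\gamma)$ is $\varepsilon_1$-aligned.

*Proof.* Put $\beta=\gamma'^{-1}\gamma\neq\gamma'^{-1}$. Suppose $d(\gamma'^{-1},\beta)\to0$ along a sequence. Then $\beta\to\infty$, and $(\beta^{-1},p')$ is eventually $\varepsilon_0/2$-aligned. Hence $\sigma(\beta^{-1},p')\to\infty$. But $\sigma(\beta^{-1},p')=\sigma(\gamma',p')-\sigma(\gamma,p)$ is bounded above. ∎

Define $S(\gamma)=\{\gamma y:y\in\Lambda,\ d(\gamma^{-1},y)\ge\varepsilon_0\}$. Since $\mu$ and $\bar\mu$ have full support in $\Lambda$, Lemma 2.1(a) gives
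$$\mu(S(\gamma))\asymp\bar\mu(S(\gamma^{-1}))\asymp e^{-|\gamma|}.$$

**Lemma 2.6.** Uniformly in $a>0$, each point lies in $O(1)$ shadows $S(\gamma)$ with $a/2<\varrho(\gamma)\le a$. Consequently $\sum_\gamma\varrho(\gamma)e^{-|\gamma|}<\infty$.

*Proof.* Among these elements choose $\gamma'$ with $|\gamma'|$ least. For any other $\gamma\ne\mathrm{id}$ among them, Lemmas 2.5 and 2.1(b) give $a/2\ll a\,\varrho(\gamma'^{-1}\gamma)$. So $\gamma'^{-1}\gamma$ lies in a fixed finite set. For the last assertion, integrate against $\mu$ and sum over dyadic $a$. ∎

We will also use that fixed point pairs of loxodromic elements are dense in $\Lambda^2$ [Tu]. It implies:

$(*)$ For all $p\in X$ and $\xi\in\Lambda$ there are $\gamma_n\to\xi$ with $(\gamma_n,p)$ $2\varepsilon_0$-aligned.

## 3. The transfer operator

Let $\Gamma_0=\{\gamma:\varrho(\gamma)\le a_0\}$, where $a_0\le a(\varepsilon_0)$ will be chosen shortly. Its complement in $\Gamma$ is finite.

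**Lemma 3.1.** There are functions $w_\gamma:X\to[0,1]$, $\gamma\in\Gamma_0$, such that:

1. $w_\gamma(p)>0$ exactly when $d(\gamma^{-1},p)>\varepsilon_0$, and $\|w_\gamma\|$ is bounded independently of $\gamma$ and $a_0$.
2. $\sum_\gamma\|w_\gamma\|e^{-|\gamma|+\eta_0\|\kappa(\gamma)\|}<\infty$ for some $\eta_0>0$.
3. The function $w_*(x)=1-\sum_\gamma w_\gamma(\gamma^{-1}x)$ is nonnegative. It vanishes on $\Gamma_0$ and $\mu$-almost everywhere.

*Proof.* Enumerate $\Gamma_0$ in order of nondecreasing $|\gamma|$, and write $\prec$ for this order. Put
$$\chi(\gamma,p)=\min\Big(1,\big(d(\gamma^{-1},p)/\varepsilon_0-1\big)_+\Big),\qquad w^0_\gamma(p)=\Big(\chi(\gamma,p)-\max_{\gamma'\prec\gamma}\chi(\gamma',\gamma'^{-1}\gamma p)\Big)_+ ,$$
with an empty maximum equal to 0. The sum $\sum_\gamma w_\gamma^0(\gamma^{-1}x)$ telescopes to $\sup_\gamma\chi(\gamma,\gamma^{-1}x)\le1$. It equals 1 for $x\in\Gamma_0$, since $\chi(x,\mathrm{id})=1$.

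To bound $\operatorname{Lip}w^0_\gamma$, it suffices to compare points $p,q$ that are both $\varepsilon_0$-aligned with $\gamma$. Suppose the term of $\gamma'\prec\gamma$ is nonzero at $p$ or $q$, and put $\beta=\gamma'^{-1}\gamma$. Lemmas 2.5 and 2.1(b) give $d(\gamma^{-1},\beta^{-1})\ll\varrho(\beta)$. So either $\beta$ lies in a fixed finite set, or it is $\varepsilon_0/2$-aligned with $p$ and $q$. In both cases $d(\beta p,\beta q)\ll d(p,q)$. Hence $\operatorname{Lip}w_\gamma^0\ll1$.

Next, if $F$ is large then $w_\gamma^0=0$ for $\gamma\notin\operatorname{Irr}(F)$. Indeed, let $\gamma=\gamma_1\gamma_2$ be a factorization as in the definition, and let $(\gamma,p)$ be $\varepsilon_0$-aligned. Then $\gamma_2^{-1}$ is close to $\gamma^{-1}$, so $\gamma_2p$ is close to $\gamma_2$, and $\chi(\gamma_1,\gamma_2p)=1$. Also $\gamma_1\in\Gamma_0$ and $|\gamma_1|<|\gamma|$. Thus $w^0_\gamma(p)=0$.

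Choose $0<b_\gamma\le\min(1,e^{-|\gamma|})$ so small that $k(x)=\sum b_\gamma\chi(\gamma,\gamma^{-1}x)$ has $\|k\|\le1$. Set
$$w_\gamma(p)=(1-k(\gamma p))\,w^0_\gamma(p)+b_\gamma\chi(\gamma,p).$$
By Lemma 2.4 and (2.3), all assertions hold except possibly the almost everywhere vanishing.

For that, recall that $\mu$ is a weak limit on $X$, as $s\downarrow1$, of probability measures $\mu_s$ proportional to $\sum_\beta P(|\beta|)e^{-s|\beta|}\delta_\beta$. Here $P$ is Patterson's subexponential weight, and the normalizing sums tend to infinity [CZZ, §8]. Lemma 2.1(a) gives
$$\mu_s(w_\gamma\circ\gamma^{-1})\ll\|w_\gamma\|e^{-|\gamma|+\eta_0\|\kappa(\gamma)\|}.$$
Since $\mu_s(w_*)\to0$, dominated convergence gives $\sum_\gamma\mu(w_\gamma\circ\gamma^{-1})=1$. ∎

For $z\in\mathfrak a_{\mathbb C}^*$ with $\operatorname{Re}z$ near $\phi$, define
$$L_zf(p)=\sum_{\gamma\in\Gamma_0}w_\gamma(p)e^{-zB(\gamma,p)}f(\gamma p).$$
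This is a holomorphic family of operators on $\operatorname{Lip}(X)$. Write $L=L_\phi=\sum_\gamma L^{(\gamma)}$, where $L^{(\gamma)}f=J_\gamma\cdot f\circ\gamma$ and $J_\gamma=w_\gamma e^{-\sigma(\gamma,\cdot)}$. Conformality of $\mu$ and Lemma 3.1(3) give
$$f\mu=\sum_\gamma\gamma_*\big((L^{(\gamma)}f)\mu\big).\tag{3.1}$$
By Lemma 2.1, with a constant independent of $a_0$,
$$\|L^{(\gamma)}f\|\ll\|w_\gamma\|e^{-|\gamma|}\big(|f(\xi_\gamma)|+\varrho(\gamma)\operatorname{Lip}f\big).$$
Since $\mu$ has full support, $\sup_\Lambda|f|\le\epsilon\operatorname{Lip}f+C_\epsilon\mu(|f|)$ for every $\epsilon>0$. By Lemma 2.6, $\sum_{\Gamma_0}\varrho(\gamma)e^{-|\gamma|}\to0$ as $a_0\to0$. We can therefore fix $a_0$ so that $\sigma(\gamma,p)\ge1$ whenever $w_\gamma(p)>0$, and
$$\sum_\gamma\|L^{(\gamma)}f\|\le\tfrac12\|f\|+C_1\mu(|f|),\tag{3.2}$$
$$\operatorname{Lip}(L_{\phi+it}f)\le\tfrac14\operatorname{Lip}f+C(1+\|t\|)\|f\|_\infty\qquad(t\in\mathfrak a^*),\tag{3.3}$$
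$$L_z\varrho\le\varrho/2\qquad\text{for real $z$ near }\phi.\tag{3.4}$$
Inequality (3.2) also holds for functions defined only on $\Lambda$.

For $\omega=(\gamma_1,\dots,\gamma_n)\in\Gamma_0^n$, put $\gamma_\omega=\gamma_1\cdots\gamma_n$ and write $L^{(\gamma_n)}\cdots L^{(\gamma_1)}f=J_\omega\cdot f\circ\gamma_\omega$. By (3.1) and (3.2),
$$\sum_{\omega\in\Gamma_0^n}\|J_\omega\cdot f\circ\gamma_\omega\|\le2^{-n}\|f\|+2C_1\mu(|f|).\tag{3.5}$$
In particular $\|L^n_{\phi+it}f\|_\infty\ll\|f\|_\infty$. Lemma 3.1(2) gives
$$\sum_{\omega\in\Gamma_0^n}\|J_\omega\|_\infty e^{\eta_0\|\kappa(\gamma_\omega)\|}\le C^n.\tag{3.6}$$

The inclusion $\operatorname{Lip}(X)\subset C(X)$ is compact. So by (3.3) and Hennion's theorem [He], each $L_{\phi+it}$ is power bounded with essential spectral radius at most $1/4$.

**Lemma 3.2.** There is a positive Lipschitz $h$ with $\mu(h)=1$ and $\|L^nf-\mu(f)h\|\ll e^{-\eta n}\|f\|$.

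*Proof.* A limit of Cesàro averages of $L^n1$ gives $h\ge0$ with $Lh=h$ and $\mu(h)=1$. By $(*)$, for every $p$ the set $\{\gamma p:J_\gamma(p)>0\}$ accumulates on all of $\Lambda$. Hence $h>0$.

Suppose $Lf=\lambda f$ with $|\lambda|=1$ and $f\ne0$. At a point $p$ maximizing $|f|/h$, the number $\lambda f(p)/h(p)$ is an average of the values $(f/h)(\gamma p)$. These values must all be equal. Thus $f=ch$ on $\Lambda$ with $c\ne0$, and integration against $\mu$ gives $\lambda=1$. The same argument applied to $f-ch$ shows that $f=ch$ on $X$. Power boundedness excludes Jordan blocks. ∎

## 4. Local self-similarity of Patterson–Sullivan measures

**Proposition 4.1.** Let $\psi\ge0$ be Lipschitz on $\Lambda$ and supported in the $\varepsilon_0$-ball about $\xi\in\Lambda$, with $\psi(\xi)>0$ and $\mu(\psi)=1$. Put $\nu=\psi\mu$. For every $a>0$ there is a probability vector $(c_\gamma)_{\gamma\in\Gamma}$ such that
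$$\nu=\sum_\gamma c_\gamma\,\gamma_*\nu,\qquad\sum_\gamma c_\gamma e^{\eta\|\kappa(\gamma)\|}<\infty\quad\text{for some }\eta>0.$$
Moreover, if $c_\gamma>0$ then $\varrho(\gamma)\le a$ and $(\gamma,\xi)$ is $\varepsilon_0/2$-aligned.

*Proof.* Put $K=\max(\|\psi\|,1+3C_1)$. By $(*)$ there is a finite set of elements $\beta$ such that every ball of radius $1/(4K)$ in $\Lambda$ contains some $\beta(\operatorname{supp}\psi)$. We may take them $2\varepsilon_0$-aligned with $\xi$, with $\varrho(\beta)\le\min(a,a_0)$. Write $\beta_*\nu=\psi_\beta\mu$, and choose $c\in(0,1/4]$ with $c\|\psi_\beta\|\le1/2$ for all of them.

We construct functions $0\le f_\omega\le J_\omega\cdot\psi\circ\gamma_\omega$, starting with $f_\emptyset=\psi$. At stage $n$, the difference $\nu-\sum_{\omega\in\Gamma_0^n}(\gamma_\omega)_*(f_\omega\mu)$ will be a nonnegative combination of translates of $\nu$, and
$$\sum_{\omega\in\Gamma_0^n}\|f_\omega\|\le KM_n,\qquad M_n:=\sum_{\omega\in\Gamma_0^n}\mu(f_\omega).$$

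The nonzero $f_\omega$ with $\|f_\omega\|\le2K\mu(f_\omega)$ carry at least half of $M_n$. Each of them is at least $\mu(f_\omega)/2$ on a ball of radius $1/(4K)$. From each we can therefore subtract some $c\mu(f_\omega)\psi_\beta$ and keep it nonnegative. This extracts the measure $c\mu(f_\omega)(\gamma_\omega\beta)_*\nu$.

The remaining mass satisfies $\frac34M_n\le M_{n+1}\le(1-c/2)M_n$, and the remaining total norm is at most $(K+\frac12)M_n$. Apply every $L^{(\gamma)}$ to every remaining function, as in (3.1). By (3.2), the new total norm is at most
$$\tfrac12(K+\tfrac12)M_n+C_1M_{n+1}\le KM_{n+1}.$$
This completes the induction.

Since $M_n\to0$, the extracted measures sum to $\nu$. For an extracted term, $J_\omega(\beta\xi)>0$. Lemma 2.2, applied to $(\omega,\beta)$ and $\xi$, gives the last assertion. Finally, (3.6) and Hölder's inequality give, for $0<s<1$,
$$\sum_{\omega\in\Gamma_0^n}\mu(f_\omega)e^{s\eta_0\|\kappa(\gamma_\omega)\|}\ll(1-c/2)^{(1-s)n}C^{sn}.$$
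This is summable in $n$ when $s$ is small. ∎

## 5. The bilinear estimate

Let $E=\mathfrak a^*$ if $\Gamma$ is Zariski dense, and $E=\mathbb R\phi$ otherwise.

**Theorem 5.1.** For each $\varepsilon>0$ there is $\eta>0$ with the following property. If $b^-,b^+$ are Borel functions on $\Lambda$, bounded by 1, with supports at distance at least $\varepsilon$, then
$$\Big|\iint e^{it\mathcal G(x,y)}b^-(x)b^+(y)\,d\bar\mu(x)\,d\mu(y)\Big|\ll_\varepsilon\|t\|^{-\eta}\qquad(t\in E\setminus\{0\}).$$

### 5.1 Algebraic preliminaries

Let $\mathsf H$ be the Zariski closure of $\Gamma$. Its orbits in $\mathcal F$ are semialgebraic and locally closed [Zi, §3.1]. By minimality, all $\mathsf H$-orbits meeting $\Lambda$ have the same closure, so they coincide. Thus $\Lambda$ lies in one orbit $Z$, which is an embedded analytic submanifold.

**Lemma 5.2.** Let $W$ be a nonempty open subset of $\Lambda$. Its Zariski closure contains $Z$. An analytic function on a connected open subset of $Z$ containing $W$ is zero if it vanishes on $W$.

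*Proof.* Choose a loxodromic $\gamma$ with $\gamma^+\in W$. In exponential coordinates, the flags transverse to $\gamma^-$ form a vector space $\mathfrak u$ with origin $\gamma^+$. The element $\gamma$ acts on it linearly, with all eigenvalues of modulus less than 1.

Let $f$ be analytic near $0\in\mathfrak u$ and vanish on $\Lambda$ near 0. Decompose its Taylor series as $\sum_\lambda f_\lambda$, into generalized eigenvectors for composition with $\gamma$. Each $f_\lambda$ is a polynomial, and for each $a>0$ only finitely many $\lambda$ have $|\lambda|\ge a$. For $y\in\Lambda\setminus\{\gamma^-\}$ and large $n$,
$$0=f(\gamma^ny)=\sum_{|\lambda|\ge a}f_\lambda(\gamma^ny)+o(a^n).$$
Each summand is $\lambda^n$ times a polynomial in $n$, so each vanishes identically in $n$. Hence $f_\lambda(y)=0$.

Taking $f$ polynomial shows that the Zariski closure of $W$ contains $\Lambda\setminus\{\gamma^-\}$, hence $\Lambda$, hence $Z$. For general $f$, every $f_\lambda$ therefore vanishes on $Z\cap\mathfrak u$. So $f|_Z$ vanishes to infinite order at $\gamma^+$. Analytic functions on $Z$ extend locally to $\mathfrak u$, and the second assertion follows. ∎

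**Lemma 5.3.** Let $t\in E\setminus\{0\}$, and let $x_0\ne y_0$ be points of $\Lambda$. The mixed derivative $\partial_x\partial_y(t\mathcal G)$ on $Z\times Z$ does not vanish identically near $(x_0,y_0)$.

*Proof.* Suppose it does. If $\Gamma$ is Zariski dense, then $Z=\mathcal F$. By (2.1), the mixed derivative then vanishes at every transverse pair. At the standard opposite pair, evaluate it on root vectors for $\alpha$ and $-\alpha$ whose bracket is the coroot $H_\alpha$. The result is $\pm t(H_\alpha)$, where $t$ is viewed in the span of the $\varpi_\beta$. As this vanishes for all $\alpha\in\theta$, we get $t=0$.

Otherwise we may take $t=\phi$. Choose distinct $x,x'\in\Lambda$ near $x_0$, with $x=\gamma^+$ for a loxodromic $\gamma$. The function $k(y)=\phi\mathcal G(x,y)-\phi\mathcal G(x',y)$ is constant on $Z$ near $y_0$. Its derivatives along the vector fields of $\operatorname{Lie}\mathsf H$ are rational.

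By Lemma 5.2, $k$ is therefore locally constant on the set of $y\in Z$ transverse to $x$ and $x'$. This set is semialgebraic, so it has finitely many components and $k$ is bounded. But for $y\in\Lambda\setminus\{\gamma^\pm\}$, (2.1) gives
$$k(\gamma^ny)=-|\gamma^n|-|\gamma^{-n}|+O(1)\to-\infty.\qquad∎$$

### 5.2 The size of a pair of cylinders

Fix $x_0\ne y_0$ in $\Lambda$. Using analytic charts of $Z$, identify small neighborhoods $O^-$ of $x_0$ and $O^+$ of $y_0$ with closed Euclidean balls of diameter 1 centered at these points. Take them so small that $O^-\times O^+\subset\mathcal F^{(2)}$, and that the last assertion of Lemma 2.1 applies on them with $\varepsilon=\varepsilon_0/8$.

Choose probability measures $\nu^-=\psi^-\bar\mu$ and $\nu^+=\psi^+\mu$. Here $\psi^\pm$ are Lipschitz and positive at the centers. Their supports lie in the concentric half balls and have $d$-diameter at most $\varepsilon_0/4$.

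Proposition 4.1, with a small parameter $a$, gives probability vectors $c^\pm$. We call the elements of their supports *letters*. Below, $u$ is a word in the letters of $c^-$ and $v$ is a word in those of $c^+$.

Each letter maps the support of its measure into itself, and is $\varepsilon_0/4$-aligned with every point of that support. Lemmas 2.1 and 2.2 have two consequences. First,
$$\|u\check x_\alpha\|\gg\|u\|_{V_\alpha^*},\qquad\|v\hat y_\alpha\|\gg\|v\|_{V_\alpha}\qquad(x\in O^-,\ y\in O^+),\tag{5.1}$$
with constants independent of $a$. Second, given $\vartheta>0$, if $a$ is small then every letter maps its ball $O^\pm$ into itself and is $\vartheta$-Lipschitz there.

Put $\Phi=t\mathcal G$, $\Phi_{u,v}(x,y)=\Phi(ux,vy)$, and
$$D(u,v)=\sup_{O^-\times O^+}\|\partial_x\partial_y\Phi_{u,v}\|.$$
Write $\square\Phi(x,x';y,y')=\Phi(x,y)-\Phi(x',y)-\Phi(x,y')+\Phi(x',y')$. Then
$$|\square\Phi_{u,v}(x,x';y,y')|\le D(u,v)\,|x-x'|\,|y-y'|\le D(u,v).$$

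**Lemma 5.4.** There is $c_0>0$ with the following property. Let $\vartheta\le\min(1/4,c_0/8)$ and let $a$ be small enough. Then there are finite sets of letters $S^\pm$ and a constant $C$ such that, for all $t\in E\setminus\{0\}$ and all words $u,v$:

1. $D(\emptyset,\emptyset)\asymp\|t\|$.
2. For every letter $s$ we have $e^{-M(s)}D(u,v)\le D(u,vs)\le\vartheta D(u,v)$, where $M(s)=C(1+\|\kappa(s)\|)$. The same holds for $D(us,v)$.
3. There are $s_1,s_2\in S^-$ and $s_3,s_4\in S^+$ such that $|\square\Phi_{u,v}|\ge c_0D(u,v)$ throughout $s_1O^-\times s_2O^-\times s_3O^+\times s_4O^+$.

*Proof.* By Lemma 5.3, $t\mapsto D(\emptyset,\emptyset)$ is a norm on $E$. This gives (1).

Write $t=\sum t_\alpha\varpi_\alpha$, and choose $\check x_\alpha,\hat y_\alpha$ analytically on the balls. Up to a function of $x$ and a function of $y$,
$$\Phi_{u,v}=\sum_\alpha t_\alpha\log|Q_\alpha|,\qquad Q_\alpha(x,y)=\frac{\langle u\check x_\alpha,v\hat y_\alpha\rangle}{\|u\|\|v\|}.$$
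Each $Q_\alpha$ is a bilinear form of norm at most 1, evaluated at $(\check x_\alpha,\hat y_\alpha)$. By (5.1) and transversality, $|Q_\alpha|\ge c_1$ on $O^-\times O^+$, with $c_1>0$ independent of $a$. The functions with these two properties form a compact set $\mathcal Q_\alpha$.

For any $Q_\alpha\in\mathcal Q_\alpha$ and any real $t_\alpha$,
$$\partial_x\partial_y\sum_\alpha t_\alpha\log|Q_\alpha|=P\Big/\prod_\alpha Q_\alpha^2,\tag{5.2}$$
where $P$ lies in a fixed finite-dimensional space $\mathcal P$ of matrix-valued analytic functions.

(2) The upper bound is the chain rule. For the lower bound, $s^{-1}$ is $e^{O(1+\|\kappa(s)\|)}$-Lipschitz on $\mathcal F$. So for some $\rho\ge e^{-O(1+\|\kappa(s)\|)}$, the least singular value of $ds$ is at least $\rho$, and $sO^+$ contains the $\rho$-ball about $sy_0$.

By analyticity and compactness, there is $n$ such that the $n$-jet is injective on $\mathcal P$ at every point of the product of the half balls. Taylor's formula then bounds the supremum of $P$ on a $\rho$-ball about such a point from below by a constant times $\rho^n\|P\|_\infty$. With (5.2), this proves (2).

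(3) Consider all functions $\sum t_\alpha\log|Q_\alpha|$ whose mixed derivative has supremum norm 1. Replace each by its box difference at $(x,x_0;y,y_0)$, which is a double integral of (5.2).

These functions form a relatively compact family in $C(O^-\times O^+)$. Each limit is analytic, and its mixed derivative is of the form $P/\prod Q_\alpha^2$ with supremum norm 1. By Lemma 5.2, applied in each variable, no limit vanishes on $\{\psi^->0\}\times\{\psi^+>0\}$.

Compactness now gives $c_0>0$ and finite sets $A^\pm\subset\{\psi^\pm>0\}$, all independent of $a$, with
$$\max_{x,x'\in A^-,\ y,y'\in A^+}|\square\Phi_{u,v}(x,x';y,y')|\ge2c_0D(u,v).$$
By self-similarity, the $2\vartheta$-ball about any point of $A^\pm$ contains $sO^\pm$ for some letter $s$. Let $S^\pm$ contain one such letter for each point. Moving the four points by at most $2\vartheta$ changes the box difference by at most $8\vartheta D(u,v)\le c_0D(u,v)$. ∎

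Fix $\vartheta$ sufficiently small compared with $c_0$, as required in Lemma 5.5 below. Then fix $a$, $c^\pm$ and $S^\pm$. Let $p_0>0$ be the least probability of a letter in $S^\pm$.

### 5.3 Cancellation at one scale

Let $|b|\le1$ be Borel. For $x\in O^-$ put
$$f_v(x)=\int e^{i(\Phi(x,vy)-\Phi(x,vy_0))}\,b(vy)\,d\nu^+(y).$$
Self-similarity gives
$$f_v=\sum_sc_s^+e^{i\tau_{v,s}}f_{vs},\qquad\tau_{v,s}(x)=\Phi(x,vsy_0)-\Phi(x,vy_0).\tag{5.3}$$
For independent letters $s_1,s_2,\dots$ of law $c^+$, define
$$H_v^2=\sum_{n\ge0}2^{-n-1}\,\mathbb E|f_{vs_1\cdots s_n}|^2,\qquad\tilde H_v^2=\sum_sc_s^+H_{vs}^2.$$
Then $H_v^2=\frac12(|f_v|^2+\tilde H_v^2)$. Jensen's inequality gives $|f_v|\le H_v\le\tilde H_v\le1$.

Define $g_v(x)\in[0,1/2]$ by $H_v^2=(1-g_v)\tilde H_v^2$, with $g_v=1/2$ where $\tilde H_v=0$. Writing $v_k=s_1\cdots s_k$ and iterating, we get for every $N$
$$|f_\emptyset(x)|^2\le\mathbb E\prod_{k=0}^N\big(1-g_{v_k}(x)\big).\tag{5.4}$$
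Expanding the variance in (5.3) gives
$$\sum_sc_s^+\Big(H_{vs}^2-|f_{vs}|^2+|e^{i\tau_{v,s}}f_{vs}-f_v|^2\Big)=\tilde H_v^2-|f_v|^2=2g_v\tilde H_v^2.\tag{5.5}$$

For $x,x'\in uO^-$ we have $|\tau_{v,s}(x)-\tau_{v,s}(x')|\le D(u,v)$. Iterating (5.3) therefore gives
$$|f_v(x)-f_v(x')|\le D(u,v)\sum_{n\ge0}\vartheta^n\,\mathbb E|f_{vs_1\cdots s_{n+1}}(x)|\le4D(u,v)H_v(x).\tag{5.6}$$
Here the remainder after $n$ steps is at most $\vartheta^nD(u,v)$. The second inequality uses $\mathbb E|f_{vs_1\cdots s_{n+1}}|\le2^{(n+2)/2}H_v$ and $\vartheta\le1/4$.

**Lemma 5.5.** For every $D_0\in(0,1)$ there is $g_0>0$, independent of $t$ and $b$, with the following property. If $D_0\le D(u,v)\le1$, then $g_v>g_0$ throughout $usO^-$ for some $s\in S^-$.

*Proof.* Put $D=D(u,v)$, and take $s_1,\dots,s_4$ from Lemma 5.4(3). Choose $g_0\le1/4$ with $2\sqrt{g_0/p_0}\le\vartheta D_0$. If the conclusion fails, there are $x\in us_1O^-$ and $x'\in us_2O^-$ with $g_v(x),g_v(x')\le g_0$.

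At both points, $0<\tilde H_v^2\le2|f_v|^2$. By (5.5), for $s\in S^+$ we have at both points
$$e^{i\tau_{v,s}}f_{vs}=f_v\,(1+O(\vartheta D)),\qquad H_{vs}\le2|f_{vs}|.$$
All implied constants in this proof are absolute. Applying (5.6) to $vs$ gives $f_{vs}(x')=f_{vs}(x)(1+O(\vartheta D))$. Hence
$$e^{i(\tau_{v,s}(x')-\tau_{v,s}(x))}=\frac{f_v(x')}{f_v(x)}\,(1+O(\vartheta D)).$$
Divide these identities for $s=s_3$ and $s=s_4$. For $\square=\square\Phi(x,x';vs_3y_0,vs_4y_0)$ we obtain $|e^{i\square}-1|=O(\vartheta D)$.

But $c_0D\le|\square|\le1$, so $|e^{i\square}-1|\ge c_0D/2$. This is a contradiction once $\vartheta$ is small compared with $c_0$. ∎

### 5.4 Proof of Theorem 5.1

Let $T=\|t\|$ be large. Let $u_j=s_1'\cdots s_j'$ be a product of independent letters of law $c^-$, independent of the $s_k$. The point $x=\lim u_jx_0$ has law $\nu^-$ and lies in every $u_jO^-$.

Put $N=\lceil\log T\rceil$ and $n=\lfloor c\log T\rfloor$. The variables $M(s)$ have an exponential moment. Choose first $c$ and then $D_0$ small. By Chernoff's bound, with probability $1-O(T^{-\eta})$,
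$$\sum_{j\le n}M(s_j')\le\tfrac12\log T,\qquad\sum_{k\le N}(1+M(s_k))\,\mathbf 1_{\{M(s_k)>\log(1/D_0)\}}\le n/2.\tag{5.7}$$

For $0\le j<n$, let $k(j)$ be the least $k$ with $D(u_j,v_k)\le1$. Since $\vartheta\le1/4$, we have $k(j)\le N$. Call $j$ *good* if $D(u_j,v_{k(j)})\ge D_0$.

Assume (5.7). Then $D(u_j,\emptyset)>1$, so $k(j)\ge1$ and
$$e^{-M(s_{k(j)})}<D(u_j,v_{k(j)})\le1.$$
For fixed $k$, the number $D(u_j,v_k)$ decreases by a factor of at least 4 when $j$ increases by 1. So at most $1+M(s_k)$ indices have $k(j)=k$. These indices are all good unless $M(s_k)>\log(1/D_0)$. By (5.7), at least $n/2$ indices are good.

Call a good index $j$ *successful* if $s'_{j+1}$ is the letter supplied by Lemma 5.5 for $(u_j,v_{k(j)})$. In that case $g_{v_{k(j)}}(x)>g_0$.

Condition on all the $s_k$ and on $s_1',\dots,s_j'$. This determines whether $j$ is good, and a good index is then successful with probability at least $p_0$. By Azuma's inequality, with probability $1-O(T^{-\eta})$ there are at least $p_0n/4$ successful indices.

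At most $N_0=1+\log(1/D_0)$ good indices share a value of $k(j)$. Averaging (5.4) over $x$ therefore gives
$$\int\Big|\int e^{it\mathcal G(x,y)}b(y)\,d\nu^+(y)\Big|^2d\nu^-(x)\ll T^{-\eta}+(1-g_0)^{p_0n/(4N_0)}\ll T^{-\eta}.$$

This proves the theorem for functions supported near $x_0$ and $y_0$, where $\psi^\pm$ are bounded below. Finitely many such product neighborhoods cover $\{(x,y)\in\Lambda^2:d(x,y)\ge\varepsilon\}$. A sufficiently fine finite partition of $\Lambda$ finishes the proof. ∎

## 6. Continuation of the Poincaré series

Put $\|f\|_T=\|f\|_\infty+T^{-1}\operatorname{Lip}f$.

**Proposition 6.1.** Let $T$ be large, let $t\in E$ with $T/2\le\|t\|\le2T$, and put $n=\lceil2\log T\rceil$. Then $\|L_{\phi+it}^{3n}\|_T\ll T^{-\eta}$.

*Proof.* Write $z=\phi+it$, and let $\|f\|_T\le1$. We first show that
$$\mu(|L_z^nf|)\ll T^{-\eta}.\tag{6.1}$$
Put $W_\gamma=\sum J_\omega$, summed over $\omega\in\Gamma_0^n$ with $\gamma_\omega=\gamma$. Then
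$$L_z^nf(y)=\sum_\gamma W_\gamma(y)e^{-itB(\gamma,y)}f(\gamma y).$$
These weights have the following properties.

- By (3.5), $\sum_\gamma\|W_\gamma\|\ll1$.
- By Lemma 2.2, if $W_\gamma(y)\ne0$ then $(\gamma,y)$ is $\varepsilon_0/2$-aligned and $\varrho(\gamma)\le T^{-2}$.
- By Lemma 3.1(3), $W_\gamma(y)e^{\sigma(\gamma,y)}$ is a sum of probabilities of distinct paths of a sub-Markov chain started at $\gamma y$. Hence $W_\gamma\ll e^{-|\gamma|}$.
- By (3.6), the terms with $\varrho(\gamma)<T^{-A}$ contribute $O(1/T)$ if $A$ is large. We discard them.

Partition $\Lambda$ into $O(\rho^{-\dim\mathcal F})$ Borel sets $I$ of small diameter at most $\rho$, and choose $y_I\in I$. By Lemma 2.1(b),(d), for $y\in I$,
$$L_z^nf(y)=\int e^{-it\mathcal G(x,y)}b_I(x)\,d\bar\mu(x)+O(\rho+T^{-1}),$$
where
$$b_I=\sum_\gamma W_\gamma(y_I)f(\gamma)e^{-it\kappa(\gamma)}\frac{\mathbf 1_{S(\gamma^{-1})}}{\bar\mu(S(\gamma^{-1}))}.$$
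Lemma 2.6 gives $|b_I|\ll\log T$. The support of $b_I$ is at distance at least $\varepsilon_0/4$ from $I$. So Theorem 5.1 gives
$$\mu(|L_z^nf|)\ll\rho+T^{-1}+\rho^{-\dim\mathcal F}T^{-\eta}\log T.$$
Taking $\rho$ to be a small negative power of $T$ proves (6.1).

By (3.3), $\|L_z^nF\|_T\ll\|F\|_\infty+4^{-n}\|F\|_T$ for every Lipschitz $F$. Applying (3.5) to $|L_z^nf|$ gives $\|L_z^{2n}f\|_\infty\ll2^{-n}T+T^{-\eta}\ll T^{-\eta}$. Now take $F=L_z^{2n}f$. ∎

**Lemma 6.2.** For $t\in E\setminus\{0\}$, the spectral radius of $L_{\phi+it}$ is less than 1.

*Proof.* Otherwise $L_{\phi+it}f=\lambda f$ with $f\ne0$ and $|\lambda|=1$. Then $|f|\le L^n|f|\to\mu(|f|)h$. Integration shows that $|f|=\mu(|f|)h>0$ on $\Lambda$.

Put $F=f/|f|$ on $\Lambda$. Equality in the triangle inequality gives $e^{-itB(\gamma,y)}F(\gamma y)=\lambda F(y)$ whenever $J_\gamma(y)>0$. Thus $L_{\phi+ikt}(hF^k)=\lambda^khF^k$ on $\Lambda$ for every $k\ge1$. Extend $hF^k$ to a Lipschitz function on $X$. For large $k$ this contradicts Proposition 6.1. ∎

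**Proposition 6.3.** For every neighborhood $\mathcal N$ of $\phi$ in $E_{\mathbb C}$ there are $\eta,A>0$ such that
$$\|(1-L_z)^{-1}\|\ll(1+\|\operatorname{Im}z\|)^A\qquad(z\in E_{\mathbb C}\setminus\mathcal N,\ \|\operatorname{Re}z-\phi\|\le\eta).$$

*Proof.* For bounded $\operatorname{Im}z$, use Lemma 6.2 and compactness.

Let $T=\|t\|$ be large, and let $b\in E$ be a unit vector. On a fixed small half disc $\{|\zeta|\le\eta_1,\ \operatorname{Re}\zeta\ge0\}$ we have $\|L_{\phi+it+\zeta b}\|_T\le C$. The subharmonic function $\log\|L^{3n}_{\phi+it+\zeta b}\|_T$ is therefore at most $C'\log T$ there. On the diameter it is at most $-c\log T$, by Proposition 6.1.

The harmonic measure of the arc tends to 0 as $\zeta\to0$. So $\|L^{3n}_{\phi+it+\zeta b}\|_T\le1/2$ for $0\le\zeta\le\eta$, with $\eta$ independent of $t$ and $b$. The Neumann series is bounded by $2\sum_{k<3n}C^k\ll T^A$. ∎

For $z\in\mathfrak a^*_{\mathbb C}$ near $\phi$, Lemma 3.2 and perturbation theory give a simple holomorphic leading eigenvalue $\lambda(z)$, with projection $\Pi_z$. The operator $(1-L_z)^{-1}-\Pi_z/(1-\lambda(z))$ is holomorphic. Moreover $d\lambda_\phi(b)=-b(\mathsf v_0)$, where
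$$\mathsf v_0=\int\sum_\gamma J_\gamma(y)h(\gamma y)B(\gamma,y)\,d\mu(y),\qquad\phi(\mathsf v_0)\ge1.$$

We now relate $L_z$ to the group. On $\Gamma$, consider the chain that moves from $x$ to $\gamma^{-1}x$ with probability $w_\gamma(\gamma^{-1}x)$ and stops with probability $w_*(x)$. Each move decreases $|x|$ by at least 1, so the chain stops. Thus, for $f\ge0$ and real $z$,
$$\sum_\gamma f(\gamma)e^{-z\kappa(\gamma)}=\sum_{\beta\in\Gamma\setminus\Gamma_0}w_*(\beta)e^{-z\kappa(\beta)}\sum_{n\ge0}L_z^nf(\beta).\tag{6.2}$$
In particular $w_*$ is not identically zero on $\Gamma$. Taking $f=\varrho$ and using (3.4) gives
$$\sum_\gamma\varrho(\gamma)e^{-(1-\eta)|\gamma|}<\infty.\tag{6.3}$$

For $f_1,f_2\in\operatorname{Lip}(X)$ put $Q(z;f_1,f_2)=\sum_\gamma e^{-z\kappa(\gamma)}f_1(\gamma)f_2(\gamma^{-1})$.

**Theorem 6.4.** The series $Q$ continues meromorphically to a tube $\|\operatorname{Re}z-\phi\|<\eta$ in $E_{\mathbb C}$.

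1. On the region in Proposition 6.3 it is holomorphic and $O(\|f_1\|\|f_2\|(1+\|\operatorname{Im}z\|)^A)$.
2. Near $\phi$, the function $(1-\lambda(z))Q$ is holomorphic and $O(\|f_1\|\|f_2\|)$.
3. $\operatorname{Res}_{s=1}Q(s\phi;f_1,f_2)=c_*\mu(f_1)\bar\mu(f_2)$ for a constant $c_*>0$.

*Proof.* Where the series converges absolutely, the definition of $w_*$ gives $Q(z;(1-L_z)f_1,f_2)=N_z(f_1,f_2)$, with
$$\begin{aligned}N_z(f_1,f_2)={}&\sum_\beta w_*(\beta)e^{-z\kappa(\beta)}f_1(\beta)f_2(\beta^{-1})\\&+\sum_{\gamma,\beta}w_\gamma(\beta)e^{-z\kappa(\gamma\beta)}f_1(\gamma\beta)\big(f_2(\beta^{-1}\gamma^{-1})-f_2(\beta^{-1})\big).\end{aligned}$$
The first sum is finite. In the second, Lemma 2.1 gives $\kappa(\gamma\beta)=\kappa(\gamma)+\kappa(\beta)+O(1)$ and bounds the last factor by $O(\varrho(\beta)\|f_2\|)$.

By Lemma 3.1(2), (2.3) and (6.3), $N_z$ is holomorphic and $O(\|f_1\|\|f_2\|)$ on a tube about $\operatorname{Re}z=\phi$. The formula $Q=N_z((1-L_z)^{-1}f_1,f_2)$ gives the continuation, and also (1) and (2).

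The residue in (3) is $\mu(f_1)N_\phi(h,f_2)/\phi(\mathsf v_0)$. Applying the same argument to $\bar\phi$ shows that it is also $\bar\mu(f_2)$ times a functional of $f_1$. So it has the stated form, with $c_*=N_\phi(h,1)/\phi(\mathsf v_0)>0$. ∎

This proves Theorem C(1).

## 7. Proofs of Theorems A and B

### 7.1 Orbit counting

**Proposition 7.1.** Let $\Psi$ be Lipschitz on $\Lambda^2\times\mathbb R$ and supported in $|\tau|\le M$. Then, with $\eta$ independent of $M$,
$$\sum_\gamma e^{-|\gamma|}\Psi(\xi_{\gamma^{-1}},\xi_\gamma,|\gamma|-T)=c_*\int\Psi\,d\bar\mu\,d\mu\,d\tau+O_M(\|\Psi\|e^{-\eta T}).$$

*Proof.* First let $\Psi=f_2\otimes f_1\otimes\psi$ with $\psi$ smooth. Put $\tilde\psi(\zeta)=\int\psi(\tau)e^{\zeta\tau}d\tau$. The sum equals
$$\frac1{2\pi i}\int_{\operatorname{Re}s=1+\eta}Q(s\phi;f_1\circ\xi,f_2\circ\xi)\,\tilde\psi(s-1)\,e^{(s-1)T}ds.$$
Move the contour to $\operatorname{Re}s=1-\eta$. Theorem 6.4 gives the main term, with error $O_M(\|f_1\|\|f_2\|\|\psi\|_{C^A}e^{-\eta T})$. In particular $\sum_{T\le|\gamma|\le T+1}e^{-|\gamma|}\ll1$.

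For general $\Psi$, use partitions of unity at scale $\rho$. They approximate $\Psi$ uniformly, within $O(\rho\|\Psi\|)$, by $O_M(\rho^{-A'})$ such products. Each has norm $O(\rho^{-A'}\|\Psi\|)$ in the above sense. The total error is $O_M(\|\Psi\|(\rho+\rho^{-2A'}e^{-\eta T}))$. Optimize in $\rho$. ∎

Approximate $e^\tau\mathbf 1_{(-1,0]}(\tau)$ from above and below by Lipschitz functions, and sum over $T,T-1,\dots$. This gives
$$\#\{\gamma:|\gamma|\le T\}=c_*e^T+O(e^{(1-\eta)T}).\tag{7.1}$$

### 7.2 Mixing

We use the classical unfolding that links counting and mixing [Ro]. Let $f_1,f_2$ be Lipschitz with compact support in $\Lambda^{(2)}\times\mathfrak a$, and let $\phi(Y)=T$ be large. Unfolding and substituting $y=\gamma y'$ gives
$$\operatorname{Cor}(Y)=\sum_\gamma\int f_1(x,\gamma y',s)\,f_2\big(\gamma^{-1}x,y',s+Y-B(\gamma,y')\big)\,e^{-\phi\mathcal G(x,\gamma y')-\sigma(\gamma,y')}\,d\bar\mu(x)\,d\mu(y')\,ds.$$
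Replace $\gamma y'$ by $\xi_\gamma$, replace $\gamma^{-1}x$ by $\xi_{\gamma^{-1}}$, and replace $B(\gamma,y')$ by $\kappa(\gamma)+\mathcal G(\xi_{\gamma^{-1}},y')$.

Wherever the old or the new integrand is nonzero, $|\gamma|=T+O(1)$, and both $(\gamma,y')$ and $(\gamma^{-1},x)$ are uniformly aligned. For the old integrand this follows from Lemma 2.3, and for the new one it is immediate. By Lemma 2.1, the replacements change the term of $\gamma$ by $O(\|f_1\|\|f_2\|\varrho(\gamma)e^{-|\gamma|})$. Hence, by (6.3),
$$\operatorname{Cor}(Y)=\sum_\gamma e^{-|\gamma|}\Psi(\xi_{\gamma^{-1}},\xi_\gamma,\kappa(\gamma)-Y)+O(\|f_1\|\|f_2\|e^{-\eta T}),\tag{7.2}$$
where
$$\Psi(x',y,\tau)=\int f_1(x,y,s)\,f_2\big(x',y',s-\tau-\mathcal G(x',y')\big)\,e^{-\phi\mathcal G(x,y)-\phi\mathcal G(x',y')}\,d\bar\mu(x)\,d\mu(y')\,ds.$$
This function has compact support and $\|\Psi\|\ll\|f_1\|\|f_2\|$. Its integral is $m_{\mathfrak a}(f_1^\Gamma)m_{\mathfrak a}(f_2^\Gamma)$.

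The same computation applies on $\Omega$, after applying $\phi$ in the last coordinate. With Proposition 7.1, it proves the formula of Theorem A with $c_*$ in place of $1/\|m\|$.

Cauchy–Schwarz now gives $c_*m(f^\Gamma)^2\le\|f^\Gamma\|_{L^2}^2$ for real $f$, so $m$ is finite. The convergence of correlations extends to $L^2$ by density. Applying it to constants gives $c_*=1/\|m\|$. This proves Theorem A and, by (7.1), the first part of Theorem B.

### 7.3 Closed orbits

Let $\Gamma$ be relatively Anosov and torsion-free. Primitive loxodromic classes correspond to closed orbits $o$ of the flow, with period $\ell(o)$. There is a compact set meeting every $\Gamma$-orbit in $\Lambda^{(2)}$ [BCZZ, §2.1]. Choose $\varepsilon\le\varepsilon_0$ so that every orbit contains a pair at distance at least $2\varepsilon$.

Let $\chi:\Lambda^2\to[0,1]$ be Lipschitz, equal to 0 where $d\le\varepsilon$ and to 1 where $d\ge2\varepsilon$. For large $R$ put
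$$k_R(x,y,s)=\chi(x,y)(R-|s|)_+,\qquad F_R=\min(1,k_R^\Gamma),\qquad W_R(x,y)=\int\frac{k_R}{\max(1,k_R^\Gamma)}(x,y,s)\,ds.$$
Then $F_R\uparrow1$ on $\Omega$. Unfolding gives
$$m(F_R)=\int W_R\,e^{-\phi\mathcal G}d\bar\mu\,d\mu,\qquad\int_oF_R=\sum_{\gamma\text{ in the class of }o}W_R(\gamma^-,\gamma^+).$$
By Lemma 2.3, applied to $g$ or $g^{-1}$, only elements with $\|\kappa(g)\|\ll R$ contribute to $k_R^\Gamma$ on $\operatorname{supp}k_R$. Hence $\|W_R\|\ll e^{CR}$.

*The truncated count.* If $d(\gamma^-,\gamma^+)\ge\varepsilon/2$, Lemmas 2.3 and 2.1(d) give
$$d(\gamma^{\pm1},\gamma^\pm)\ll\varrho(\gamma),\qquad\ell(\gamma)=|\gamma|+\phi\mathcal G(\gamma^-,\gamma^+)+O(\varrho(\gamma)).$$
Conversely, by contraction, all but finitely many $\gamma$ with $d(\xi_{\gamma^{-1}},\xi_\gamma)\ge\varepsilon$ are loxodromic with $d(\gamma^-,\gamma^+)\ge\varepsilon/2$.

Let $\psi$ be Lipschitz and supported in $[-2,2]$. Apply Proposition 7.1 to $W_Re^{-\phi\mathcal G}\psi(\tau+\phi\mathcal G)$, and use (6.3). By (7.1), only $O(Te^{T/2})$ of the contributing elements are proper powers. We obtain
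$$\sum_oe^{-\ell(o)}\psi(\ell(o)-T)\int_oF_R=c_*m(F_R)\int\psi+O(\|\psi\|e^{CR-\eta T}).\tag{7.3}$$

*Long excursions.* We claim that $F_R\not\equiv1$ on at most $O(e^{T-\eta R})$ orbits of period at most $T+2$.

Lift such an orbit to the axis $(x,y)$ of $\gamma$. Call $g$ a *visit* if $d(g^{-1}x,g^{-1}y)\ge2\varepsilon$, and call $\tau_g=\sigma(g,g^{-1}y)$ its time. The visit times form a nonempty $\ell(\gamma)$-periodic set, which is locally finite by Lemma 2.3. It has a gap of length at least $2R-2$.

After conjugating, this gap is $(0,\tau_g)$, where $\mathrm{id}$ and $g$ are visits and $\tau_g\le\ell(\gamma)$. Lemma 2.3 gives
$$|g|=\tau_g+O(1),\qquad|g^{-1}\gamma|=\ell(\gamma)-\tau_g+O(1).$$
Moreover $g\in\operatorname{Irr}(F)$ for a fixed large $F$. Otherwise write $g=g_1g_2$ as in the definition. By Lemmas 2.1 and 2.3, $g_1^{-1}x$ is close to $g_1^{-1}$ and $g_1^{-1}y$ is close to $g_2$. So $g_1$ is a visit. Its time is $|g_1|+O(1)=\tau_g-|g_2|+O(1)$, which lies inside the gap, a contradiction.

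By (7.1) and Lemma 2.4, the number of such orbits is therefore
$$\ll\sum_{g\in\operatorname{Irr}(F),\ |g|\ge2R-C}e^{T-|g|}\ll e^{T-\eta R}.$$

*Conclusion.* Combining this with (7.3) gives
$$\sum_o\ell(o)e^{-\ell(o)}\psi(\ell(o)-T)=c_*m(F_R)\int\psi+O\big(\|\psi\|(e^{CR-\eta T}+Te^{-\eta R})\big).$$
Take $T=C'R$ with $C'$ large. Comparing $R$ with $R+1$ shows that $m(F_{R+1})-m(F_R)$ is exponentially small. Hence $c_*m(F_R)=1+O(e^{-\eta R})$, and the left side equals $\int\psi+O(\|\psi\|e^{-\eta T})$.

As for (7.1), it follows that $\sum_{\ell(o)\le T}\ell(o)=e^T+O(e^{(1-\eta)T})$. Partial summation completes the proof of Theorem B. ∎

## 8. Local mixing and Corollary D

### 8.1 Proof of Theorem C(2)

Let $\Gamma$ be Zariski dense, so that $E=\mathfrak a^*$. The case $r=1$ is Theorem A, so assume $r\ge2$. Put $\mathsf v=\mathsf v_0/\phi(\mathsf v_0)$ and $V=\{b\in\mathfrak a^*:b(\mathsf v)=0\}$. We identify $V$ with the dual of $\ker\phi$.

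**Lemma 8.1.** The Hessian of $\lambda$ at $\phi$ is positive definite on $V$.

*Proof.* Let $b\in V\setminus\{0\}$. Since $b(\mathsf v_0)=0$, Lemma 3.2 gives a real Lipschitz $k$ with
$$(1-L)(hk)=\sum_\gamma J_\gamma\cdot h\circ\gamma\cdot bB(\gamma,\cdot).$$
Put $M(\gamma,p)=bB(\gamma,p)+k(\gamma p)-k(p)$. Then $\sum_\gamma J_\gamma(p)h(\gamma p)M(\gamma,p)=0$. Expanding the operator $f\mapsto e^{\tau k}L_{\phi+\tau b}(e^{-\tau k}f)$ at $f=h$ gives
$$\lambda(\phi+\tau b)=1+\frac{\tau^2}2\int\sum_\gamma J_\gamma(y)h(\gamma y)M(\gamma,y)^2\,d\mu(y)+O(\tau^3).$$
If the integral vanished, then $M(\gamma,y)=0$ whenever $y\in\Lambda$ and $J_\gamma(y)>0$. The function $he^{-ik}$ would then be fixed on $\Lambda$ by $L_{\phi+ib}$, contradicting Lemma 6.2. ∎

For small $b\in V$, the equation $\lambda(s\phi+ib)=1$ therefore has a unique solution near 1. It is analytic in $b$, and
$$s(b)=1-q(b)+O(\|b\|^3)$$
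with $q$ positive definite.

Let $\Psi\in C_c^\infty(\mathcal F^2\times\mathfrak a)$. We claim that, for small $b_0$ and uniformly in $w\in\ker\phi$,
$$\sum_\gamma e^{-|\gamma|}\Psi(\xi_{\gamma^{-1}},\xi_\gamma,\kappa(\gamma)-T\mathsf v-w)=\int_{b\in V,\ \|b\|\le b_0}e^{T(s(b)-1)+ib(w)}A_\Psi(b)\,db+O(e^{-\eta T}).\tag{8.1}$$
Here $A_\Psi$ is smooth, $A_\Psi(0)=c_*\int\Psi\,d\bar\mu\,d\mu\,dY$, and $db$ is normalized for Fourier inversion.

Expand $\Psi$ in Laplace eigenfunctions on the two copies of $\mathcal F$. The expansion converges rapidly, so it suffices to treat $\Psi=f_2\otimes f_1\otimes\psi$. With $\tilde\psi(z)=\int\psi(Y)e^{z(Y)}dY$, the left side is
$$\int_V\frac1{2\pi i}\int_{\operatorname{Re}s=1+\eta}Q(s\phi+ib;f_1\circ\xi,f_2\circ\xi)\,\tilde\psi((s-1)\phi+ib)\,e^{(s-1)T+ib(w)}\,ds\,db.$$
For $\|b\|\le b_0$, move the contour to a line $\operatorname{Re}s=1-\eta$. Take $b_0$ so small that $\operatorname{Re}s(b)>1-\eta/2$. The only pole crossed is $s(b)$, and its residue gives the main term.

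For $\|b\|>b_0$, Theorem 6.4 with a smaller $\mathcal N$ allows a smaller uniform shift that crosses no pole. The shifted integrals are exponentially small, because $\tilde\psi$ decays rapidly and $Q$ grows polynomially. This proves (8.1).

For smooth $f_1,f_2$, the function $\Psi$ in (7.2) is smooth. So $\operatorname{Cor}(T\mathsf v+w)$ equals the right side of (8.1). Replace $w$ by $\sqrt T\,w$ and $b$ by $b/\sqrt T$. Since $\operatorname{Re}s(b)\le1-q(b)/2$ for small $b$, Taylor expansion gives, uniformly in $w$,
$$T^{\frac{r-1}2}\operatorname{Cor}(T\mathsf v+\sqrt T\,w)=A_\Psi(0)\int_Ve^{-q(b)+ib(w)}db+O(T^{-1/2}).$$
This is the Gaussian formula. For $w=0$, continue the Taylor expansion to any order. The coefficients of odd powers of $T^{-1/2}$ are integrals of odd functions, so they vanish. ∎

### 8.2 Proof of Corollary D

(1) For real $z$ near $\phi$ we have $\Pi_z1>0$. By (6.2), the series $\sum e^{-z\kappa(\gamma)}$ then converges exactly when $\lambda(z)<1$. So the hypersurface is locally $\{\lambda=1\}$, and $d\lambda_\phi\ne0$. This argument does not use Zariski density.

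(2) Let $\psi_\Gamma$ be the $\theta$-growth indicator, $u$ its unit direction of maximal growth, and $\delta=\psi_\Gamma(u)$. The form $\phi=\delta\langle u,\cdot\rangle$ is proper on $\kappa(\Gamma)$ and tangent to $\psi_\Gamma$ at $u$ [ELO, §1]. By [CZZ, Theorem 10.1] it is positive on the limit cone. Its critical exponent is therefore $\max\psi_\Gamma/\phi=1$.

If $b(\mathsf v)>0$, the Poincaré series of $\phi+\tau b$ converges for small $\tau>0$, by the proof of (1). Hence $(\phi+\tau b)(u)\ge\psi_\Gamma(u)=\phi(u)$, so $b(u)\ge0$. It follows that $u$ is a positive multiple of $\mathsf v$.

Edwards–Lee–Oh [ELO, Theorem 1.4] prove the asserted asymptotic for Zariski dense transverse groups under the following hypothesis, which we state for the normalization $T^{(r-1)/2}$. For continuous compactly supported observables, $T^{(r-1)/2}\operatorname{Cor}(Tu+\sqrt T\,w)$ is bounded uniformly in $T\ge1$ and $w\in\ker\phi$. For fixed $w$, it converges to $J(w)$ times the product of the integrals, where $J$ is positive and bounded.

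Theorem C(2) gives this for smooth observables. Uniform approximation, with a fixed smooth majorant for the error, gives it for continuous ones. ∎
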